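\documentclass[10pt,a4paper,reqno,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\F}{\mathscr{F}}

\begin{document}

\title[Inversion of the multilayer process]{The stochastic heat equation and the inversion of the multilayer process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lun and Warren proved that the multilayer process of O'Connell and Warren is Markov in the filtration of the white noise that drives it. We prove that the state of the full process at a single time $t$ in fact determines the noise on all of $[0,t]\times\R$, and that no piece of any layer can be dispensed with. Thus the continuum geometric RSK correspondence, from white noise to the KPZ line ensemble, is almost surely invertible. The inverse is explicit. We also find all rectangles on which the time $t$ fundamental solution of the stochastic heat equation determines the noise.
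\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $W$ be a space-time white noise and let $p_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$. The partition functions of O'Connell and Warren \cite{OW16} are given, for $n\geq1$, $t>0$ and $x,y\in\R$, by
\begin{equation}\label{eq:chaos}
Z_n(t,x,y)=p_t(x-y)^n\bigg(1+\sum_{k=1}^\infty\int_{0<s_1<\cdots<s_k<t}\int_{\R^k}R_k(\mathbf{s},\z)\,W^{\otimes k}(\mathrm{d}\mathbf{s},\mathrm{d}\z)\bigg).
\end{equation}
Here $R_k$ is the $k$-point correlation function of $n$ non-intersecting Brownian bridges from $(0,x)$ to $(t,y)$, and we put $Z_0=1$. The function $Z_1$ is the fundamental solution of the stochastic heat equation (SHE)
\[
\partial_tu=\tfrac12\partial_y^2u+u\dot W.
\]
For fixed $x$, the \emph{multilayer process} is $\Z_t=(Z_n(t,x,\cdot))_{n\geq1}$. The map from the noise to $\Z_t$ is the continuum counterpart of the geometric RSK correspondence. Up to additive constants, the curves $h_n=\log(Z_n/Z_{n-1})$ form the KPZ line ensemble of Corwin and Hammond \cite{CH16}, as was proved by Nica \cite{Ni21}.

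Let $\F_t$ be the $\sigma$-field generated by the noise on $[0,t]\times\R$. All $\sigma$-fields are completed by the null sets. Lun and Warren \cite[Theorem 1.1]{LW16} showed that the first $n$ layers form a Markov process with respect to $(\F_t)$. Consequently
\begin{equation}\label{eq:markov}
\E[\Phi\mid\F_t]=\E[\Phi\mid\Z_t]
\end{equation}
whenever $\Phi$ is a bounded function of the future $(\Z_r)_{r\geq t}$. Our main result is that \eqref{eq:markov} holds for \emph{every} integrable $\Phi$. The present state contains the entire past, including the noise.

\begin{theorem}\label{thm:main}
For every $t>0$ and $x\in\R$,
\[
\sigma\big(Z_n(t,x,y):n\geq1,\ y\in\R\big)=\F_t.
\]
If, for a single $m\geq1$ and a single interval $(c,d)$, the variables $Z_m(t,x,y)$ with $c<y<d$ are left out, then the $\sigma$-field becomes strictly smaller than $\F_t$.
\end{theorem}

In particular the multilayer process is deterministic when run backwards in time. The second assertion shows that the first has no analogue for finitely many layers.

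The heart of the proof is an inverse problem for the SHE: to find the potential inside a strip from the fundamental solution across it. We can say exactly which rectangles of data suffice.

\begin{theorem}\label{thm:sheet}
Let $t>0$ and let $I,J\subseteq\R$ be intervals of positive length. Then
\[
\sigma\big(Z_1(t,x,y):x\in I,\ y\in J\big)=\F_t
\]
if and only if $I\times J$ is not contained in any quadrant of the form $[x_0,\infty)\times(-\infty,y_0]$ or $(-\infty,x_0]\times[y_0,\infty)$.
\end{theorem}

Earlier work on what the layers determine concerns the two boundary times $0$ and $t$. Wu \cite{Wu23,Wu24} showed that the KPZ sheet $\log Z_1(t,\cdot,\cdot)$ is a function of the KPZ line ensemble, in analogy with the construction of the Airy sheet in \cite{DOV22}; see also \cite{VW25}. Dauvergne and Syed \cite{DS26b} found a different representation of the sheet, as a series obtained from the Jacobi identity, using their estimates \cite{DS26a} for the lines of high index. These results do not recover the solution at intermediate times, or the noise.

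The closest result to ours is at zero temperature. Dauvergne and Vir\'ag \cite{DV24} proved that the Airy line ensemble determines the directed landscape on a strip, which had been conjectured in \cite{DZ21}. They deduce this from an inversion of RSK on a half-plane, and their inverse on the strip is not fully explicit. Their theorem concerns the scaling limit $t\to\infty$ and does not give one for the SHE. We take from \cite{DV24} the idea of using many non-intersecting paths as an obstacle which pins one further path at an intermediate time. At positive temperature the obstacle and the further path remain random when the noise is given, and we must show that the obstacle nevertheless has a sharp edge. We obtain this from total positivity, with only a law of large numbers as quantitative input.

We now state the results that we rely on. From here on $t$ is fixed. For $0\leq r<s$, let $u_{r,s}(x,y)$ be the value at $(s,y)$ of the solution of the SHE started from $\delta_x$ at time $r$. Write $u=u_{0,t}$, $Z_n(x,y)=Z_n(t,x,y)$ and
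\[
\bar u_{r,s}(x,y)=\frac{u_{r,s}(x,y)}{p_{s-r}(x-y)},\qquad
\bar Z_n(x,y)=\frac{Z_n(x,y)}{p_t(x-y)^n},\qquad
\theta_n=\frac{Z_{n+1}Z_{n-1}}{Z_n^2}.
\]

\begin{theorem}[\cite{AKQ14,AJRS22}]\label{thm:polymer}
The field $u_{r,s}(x,y)$ has a jointly continuous, strictly positive version such that $u_{r,s}(x,y)=\int u_{r,q}(x,z)u_{q,s}(z,y)\rd z$ for all $r<q<s$ and $x,y$. Given $x,y$, there is almost surely a probability measure $\Q_{x,y}$ on continuous paths $(X_s)_{0\leq s\leq t}$ under which, for $0<s_1<\cdots<s_j<t$, the vector $(X_{s_1},\ldots,X_{s_j})$ has density
\[
u_{0,s_1}(x,z_1)\,u_{s_1,s_2}(z_1,z_2)\cdots u_{s_j,t}(z_j,y)/u(x,y).
\]
\end{theorem}

Let $\Delta_n$ be the Vandermonde determinant, $\one_n=(1,\ldots,1)\in\R^n$ and $\mathcal W_n=\{z_1<\cdots<z_n\}$.

\begin{theorem}[\cite{OW16,LW20,LW16}]\label{thm:M}
For fixed $r<s$, almost surely
\[
M^{r,s}_n(\x,\y)=\frac{\det[u_{r,s}(x_i,y_j)]_{i,j=1}^n}{\Delta_n(\x)\Delta_n(\y)}
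\]
extends to a continuous, strictly positive function on $\R^n\times\R^n$. For fixed $r<q<s$ and $\x,\y\in\R^n$, almost surely
\begin{equation}\label{eq:flow}
M_n^{r,s}(\x,\y)=\int_{\mathcal W_n}M_n^{r,q}(\x,\z)M_n^{q,s}(\z,\y)\Delta_n(\z)^2\rd\z .
\end{equation}
With $M_n=M_n^{0,t}$ and $M_0=1$ we have
\begin{equation}\label{eq:diag}
M_n(x\one_n,y\one_n)=Z_n(x,y)\prod_{i=0}^{n-1}\frac1{i!\,t^i},
\end{equation}
and the Toda equations hold in the integrated form
\begin{equation}\label{eq:toda}
\log\frac{Z_n(x,y)Z_n(x',y')}{Z_n(x,y')Z_n(x',y)}=\frac nt\int_x^{x'}\!\!\int_y^{y'}\theta_n .
\end{equation}
\end{theorem}

The continuity and positivity are the main result of \cite{LW20}, while \eqref{eq:flow} is \cite[Corollary 6.2]{OW16} and \eqref{eq:toda} is \cite[Proposition 3.2]{LW16}. We also use the Gibbs property of the KPZ line ensemble and an inequality of Chen, which are stated where they are needed.

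If $\ell$ is an affine function, then $\dot W(r,z+\ell(r))$ is a white noise generating the same $\F_t$. By the chaos expansions, the normalised fields built from it are $\bar u_{r,s}(x+\ell(r),y+\ell(s))$ and $\bar Z_n(x+\ell(0),y+\ell(t))$. We call this \emph{shear invariance}. It implies that the law of $(\bar Z_n(x,y))_{n\geq1}$ does not depend on $(x,y)$. Similarly, reflecting the noise in space replaces $u(x,y)$ by $u(-x,-y)$, and reversing time on $[0,t]$ replaces it by $u(y,x)$.

Section \ref{sec:inverse} describes the inverse map. Section \ref{sec:schur} contains the determinantal identities and inequalities, and in Section \ref{sec:lln} we combine them with the Toda equations to obtain a law of large numbers. The theorems are proved in Section \ref{sec:proofs}. A bound on the free energy of $n$ paths is proved in the Appendix.

\section{Description of the inverse map}\label{sec:inverse}

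Fix a base point $(a,b)\in\R^2$, which we suppress in the notation. For $k\geq0$ let
\[
m_k(x,y)=\frac{M_{k+1}\big((a\one_k,x),(b\one_k,y)\big)}{M_k(a\one_k,b\one_k)},
\]
and for $x>a$ and $y>b$ define
\begin{gather*}
T_k(x,y)=(x-a)^k(y-b)^km_k(x,y),\qquad F_k(x,y)=T_k(x,y)/u(x,y),\\
\alpha_k(x)=(x-a)^km_k(x,b),\qquad\beta_k(y)=(y-b)^km_k(a,y),\qquad\gamma_k=m_k(a,b).
\end{gather*}
All of these are functions of the kernel $u$. One may think of $F_k(x,y)$ as the probability, given the noise, that a polymer from $x$ to $y$ stays to the right of $k$ non-intersecting polymers from $a$ to $b$. We shall see in Lemma \ref{lem:integral} that
\begin{equation}\label{eq:beta}
\beta_k(y)=t^{-k}u(a,y)\int_{b<y_k<\cdots<y_1<y}\prod_{j=1}^k\theta_j(a,y_j)\rd\y ,
\end{equation}
so $\beta_k$ can be read from the layers $Z_n(a,\cdot)$.

The first stage of the inversion goes from the layers to $u$. It is a form of the theorem of Wu mentioned above. We include a short proof, since we need the statement on the probability space of the noise.

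\begin{proposition}\label{prop:sheet}
Let $x>a$ and take $b=-kt/(x-a)$. For all $y,y'\in\R$, as $k\to\infty$,
\[
\beta_k(y')/\beta_k(y)\longrightarrow u(x,y')/u(x,y)\quad\text{in probability.}
\]
Moreover, for all $r<s$ and $x,y\in\R$, in probability,
\begin{equation}\label{eq:average}
\frac1{u_{r,s}(x,y)}=\lim_{N\to\infty}\frac1N\int_{y-N}^y\frac{u_{r,s}(x,y')}{u_{r,s}(x,y)}\,\frac{\mathrm{d}y'}{p_{s-r}(x-y')}.
\end{equation}
\end{proposition}

The case $x<a$ follows by reflection. The second stage, which is the new one, goes from $u$ to the interior of the strip.

\begin{theorem}\label{thm:inverse}
Fix $0<s<t$ and $0<v<1$, and define $\zeta_v$ by $\Q_{0,0}(X_s>\zeta_v)=v$. For $L=1,2,\ldots$ take
\[
(a,b)=\big(-Ls,\,-L(t-s)\big),\qquad k_L=\max\{k:F_k(0,0)\geq v\}.
\]
Then $k_L$ is almost surely finite and for all $x,y\in\R$, in probability as $L\to\infty$,
\begin{align}
T_{k_L}(x,y)&\longrightarrow\int_{\zeta_v}^\infty u_{0,s}(x,z)\,u_{s,t}(z,y)\rd z,\label{eq:limT}\\
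\frac{\beta_{k_L}(y)}{\beta_{k_L}(0)}&\longrightarrow\Lambda_v(y):=\frac{u_{s,t}(\zeta_v,y)}{u_{s,t}(\zeta_v,0)}.\label{eq:limbeta}
\end{align}
Furthermore, in probability,
\begin{equation}\label{eq:zeta}
\zeta_v=\lim_{y\to-\infty}\Big(\frac y2+\frac{t-s}{y}\log\Lambda_v(y)\Big).
\end{equation}
\end{theorem}

The picture behind the theorem is that $k_L$ paths from $a$ to $b$ fill a large ellipse. This ellipse comes within a bounded distance of the line $z=0$ only at times close to $s$, so in the limit it acts as a horizontal half-line. When there is no noise, $F_k(x,y)$ is the probability that a Poisson variable of mean $(x-a)(y-b)/t$ is at least $k$, and \eqref{eq:limT} is the central limit theorem.

The quantiles $\zeta_v$ give the density $u_{0,s}(0,z)u_{s,t}(z,0)/u(0,0)$ of $X_s$, while \eqref{eq:limbeta} and \eqref{eq:average} give $u_{s,t}(z,0)$. So we obtain $u_{0,s}(0,z)$ throughout the strip, and the noise is then read from the SHE.

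The result can be phrased as a conjugacy. In \cite[Theorem 2.1]{LW16} the evolution of the layers is conjugated to a flow induced by the SHE. Let $\mathcal Z_t$ be the map taking $W|_{[0,t]}$, viewed as a Brownian sheet, to $\Z_t$. By Theorem \ref{thm:main} it has an almost sure measurable inverse, and for $0<s<t$, almost surely,
\[
\Z_t=\mathcal Z_t\big(\mathcal Z_s^{-1}\Z_s\oplus W|_{(s,t]}\big),\qquad
\Z_s=\mathcal Z_s\big((\mathcal Z_t^{-1}\Z_t)|_{[0,s]}\big),
\]
where $\oplus$ denotes concatenation. Thus the forward dynamics of the full process is conjugate to appending noise, and the backward dynamics to deleting it.

\section{Schur complements of non-smooth kernels}\label{sec:schur}

This section is deterministic. The inequalities use only the continuity and strict positivity of the $M_n$, so they apply equally to each $u_{r,s}$. For $\x,\y\in\R^k$ put $m(x,y)=M_{k+1}((\x,x),(\y,y))/M_k(\x,\y)$. Dividing the Jacobi identity for determinants by Vandermonde factors gives
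\begin{multline}\label{eq:jacobi}
m(x,y)m(x',y')-m(x,y')m(x',y)\\
=(x'-x)(y'-y)\,\frac{M_{k+2}((\x,x,x'),(\y,y,y'))}{M_k(\x,\y)}
\end{multline}
for distinct coordinates, and hence everywhere by continuity. In particular $m(x',y)/m(x,y)$ is strictly increasing in $y$ when $x<x'$, and likewise with the variables exchanged. The case $k=0$ is the kernel $u$ itself.

\begin{lemma}\label{lem:mono}
The function
\[
\Pi(\x,x;\y,y)=\frac{M_{k+1}((\x,x),(\y,y))}{M_k(\x,\y)\,u(x,y)}\prod_{i=1}^k(x-x_i)_+(y-y_i)_+
\]
takes values in $[0,1]$ and is non-decreasing in $x$ and in $y$.
\end{lemma}

\begin{proof}
We may assume that $x>\max x_i$ and $y>\max y_i$, as otherwise $\Pi=0$. Let $m^{(j)}$ be the function $m$ built from the first $j$ coordinates of $\x$ and $\y$. By \eqref{eq:jacobi},
\begin{equation}\label{eq:step}
(x-x_{j+1})(y-y_{j+1})\frac{m^{(j+1)}(x,y)}{m^{(j)}(x,y)}
=1-\frac{m^{(j)}(x,y_{j+1})\,m^{(j)}(x_{j+1},y)}{m^{(j)}(x,y)\,m^{(j)}(x_{j+1},y_{j+1})}.
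\end{equation}
The left side is positive. The right side is less than $1$, and it increases in $x$ and in $y$ by the remark after \eqref{eq:jacobi}. The product over $0\leq j<k$ is $\Pi$.
\end{proof}

Note that $F_k(x,y)=\Pi(a\one_k,x;b\one_k,y)$. Put $S_k=u-T_k$. The expansion \eqref{eq:expansion} below, with its terms written as iterated integrals, is the one used in \cite{DS26b}.

\begin{lemma}\label{lem:sandwich}
For $x>a$ and $y>b$,
\begin{equation}\label{eq:expansion}
T_k(x,y)-T_{k+1}(x,y)=\frac{\alpha_k(x)\beta_k(y)}{\gamma_k},\qquad
S_k(x,y)=\sum_{j<k}\frac{\alpha_j(x)\beta_j(y)}{\gamma_j}.
\end{equation}
In particular $F_k$ decreases in $k$. For $k\geq1$, any $x,x'>a$, and $b<y\leq y'$,
\begin{equation}\label{eq:sandwich}
\frac{S_k(x',y')}{S_k(x',y)}\leq\frac{\beta_k(y')}{\beta_k(y)}\leq\frac{T_k(x,y')}{T_k(x,y)}.
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{eq:step} with all $x_i=a$ and $y_i=b$ gives \eqref{eq:expansion}, since $T_0=u$. The ratio $T_k(x,y)/\beta_k(y)=(x-a)^km_k(x,y)/m_k(a,y)$ increases in $y$, which is the right-hand inequality. Subtracting $\alpha_k(x)/\gamma_k$ shows that $T_{k+1}(x,y)/\beta_k(y)$ increases in $y$. Divide by $(x-a)^{k+1}$ and let $x\downarrow a$ to see that $\beta_{k+1}/\beta_k$ is non-decreasing, for every $k\geq0$. By \eqref{eq:expansion}, $S_k(x',\cdot)/\beta_k$ is therefore non-increasing, which is the left-hand inequality.
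\end{proof}

The next lemma is a version of \cite[Proposition 4.2]{LW16}. The differentiation of a symmetric function along the diagonal comes from the proof of \cite[Lemma 3.1]{LW16}.

\begin{lemma}\label{lem:integral}
Formula \eqref{eq:beta} holds. So does the formula for $\alpha_k$ obtained by exchanging the two variables.
\end{lemma}

\begin{proof}
For $k=0$ this is the definition, so let $k\geq1$. Abbreviate $M_j(a\one_j,\y)$ to $M(\y)$. For $\w\in\R^{k-1}$ let
\[
D(z,z')=(z'-z)\frac{M(\w,z,z')}{M(\w,z)M(\w,z')}.
\]
In \eqref{eq:jacobi} take $\x=a\one_{k-1}$, $\y=\w$, $x=a$ and $(y,y')=(z,z')$, and divide by $(x'-a)m(a,z)m(a,z')$. The left side becomes the increment from $z$ to $z'$ of a function of one variable. The right side tends to $M(\w)D(z,z')$ as $x'\to a$. Hence $D(z,y)=D(z,z')+D(z',y)$, and so
\[
\partial_zD(z,y)=-M(\w,z,z)/M(\w,z)^2.
\]
The symmetric function $H(\z)=\prod_{i=1}^k(y-z_i)\,M(\z,y)/M(\z)$ on $\R^k$ satisfies
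\[
H(\w,z)=\prod_{i=1}^{k-1}(y-w_i)\,M(\w,y)\,D(z,y).
\]
Thus all its partial derivatives exist and are continuous. Since $\beta_k(y)=H(b\one_k)$, summing them and using \eqref{eq:diag} gives
\[
\partial_b\beta_k(y)=-k\,\frac{M(b\one_{k+1})M(b\one_{k-1})}{M(b\one_k)^2}\,\beta_{k-1}(y)=-t^{-1}\theta_k(a,b)\beta_{k-1}(y).
\]
As $\beta_k(y)$ vanishes at $b=y$, the formula follows by induction.
\end{proof}

\section{The Toda equations and a law of large numbers}\label{sec:lln}

In this section $C$ denotes constants depending only on $t$, and $\Psi(r)=r-1-\log r\geq0$. The following bound is proved in the Appendix.

\begin{proposition}\label{prop:free}
The variable $\log\bar Z_n(x,y)$ is integrable, and its mean $f_n$ satisfies
\[
-\tfrac12\big(\pi\sqrt{2t}\,n^{3/2}+tn\big)\leq f_n\leq0.
\]
\end{proposition}

The identity $\E\theta_j=1$ below is due to Dauvergne and Syed \cite{DS26a}, who derived it from the Gibbs property. They also proved concentration of $h_k$ on the scale $k^{3/4+\varepsilon}$.

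\begin{lemma}\label{lem:theta}
At each point $(x,y)$ we have $\E\theta_j=1$ and $\sum_{j=1}^k\E|\log\theta_j|\leq Ck^{3/4}$.
\end{lemma}

\begin{proof}
By shear invariance the left side of \eqref{eq:toda} has mean $n(x'-x)(y'-y)/t$, and $\E\theta_n$ is constant. Hence $\E\theta_n=1$. Let $d_j=f_j-f_{j+1}$, where $f_0=0$. Then $d_0\geq0$ and
\[
0\leq\E\Psi(\theta_j)=-\E\log\theta_j=d_j-d_{j-1}.
\]
So $d_j$ is non-decreasing, and
\[
\sum_{j=1}^k\E\Psi(\theta_j)\leq d_k\leq\frac{f_k-f_{2k}}k\leq C\sqrt k.
\]
Now use the elementary bound $|\log r|\leq\Psi(r)+\sqrt{2\Psi(r)}$ and the Cauchy--Schwarz inequality.
\end{proof}

Without noise the quantities $\alpha_k$, $\beta_k$ and $\gamma_k$ would be
\[
\alpha_k^0(x)=\frac{(x-a)^kp_t(x-b)}{k!\,t^k},\qquad
\beta_k^0(y)=\frac{(y-b)^kp_t(a-y)}{k!\,t^k},\qquad
\gamma_k^0=\frac{p_t(a-b)}{k!\,t^k}.
\]
These satisfy
\begin{equation}\label{eq:poisson}
\frac{\alpha_k^0(x)\beta_k^0(y)}{\gamma_k^0\,p_t(x-y)}=e^{-\lambda}\frac{\lambda^k}{k!},\qquad\lambda=\frac{(x-a)(y-b)}t.
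\end{equation}
Write $\bar\alpha_k=\alpha_k/\alpha_k^0$, and define $\bar\beta_k$ and $\bar\gamma_k$ in the same way.

\begin{lemma}\label{lem:betabound}
For all $k\geq1$, $a\in\R$ and $b<y$ we have $\E|\log\bar\beta_k(y)|\leq Ck^{3/4}$.
\end{lemma}

\begin{proof}
By \eqref{eq:beta}, $\bar\beta_k(y)$ is $\bar u(a,y)$ times the average of $\prod_j\theta_j(a,y_j)$ over a simplex. Jensen's inequality and Lemma \ref{lem:theta} show that the negative part of $\log\bar\beta_k(y)$ has mean at most $Ck^{3/4}$. The same holds for $\log\bar\alpha_k(x)$, for every $x>a$. By \eqref{eq:diag} we have $\bar\gamma_k=\bar u(a,b)\prod_{j=1}^k\theta_j(a,b)$, so $\E|\log\bar\gamma_k|\leq Ck^{3/4}$.

For the positive part, choose $x$ so that $\lambda=k$. Then \eqref{eq:poisson} is at least $1/(e\sqrt k)$. Since $\alpha_k(x)\beta_k(y)/\gamma_k\leq u(x,y)$ by \eqref{eq:expansion},
\[
\log\bar\beta_k(y)\leq\log\bar u(x,y)+\log\bar\gamma_k-\log\bar\alpha_k(x)+\log(e\sqrt k).
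\]
The positive part of the right side has mean at most $Ck^{3/4}$.
\end{proof}

\begin{proposition}\label{prop:lln}
Consider a deterministic sequence of values of $(k,a,b,x,y)$ with $x>a$, $y>b$, $k\to\infty$ and
\[
\frac{(x-a)(y-b)}{kt}\to r\in(0,\infty).
\]
Then, in probability, $F_k(x,y)\to0$ if $r<1$ and $F_k(x,y)\to1$ if $r>1$.
\end{proposition}

\begin{proof}
Define $y'$ by $(x-a)(y'-b)=kt$ and put
\[
U=\frac{\beta_k(y)\,u(x,y')}{\beta_k(y')\,u(x,y)}.
\]
If $r<1$ then eventually $y<y'$, and the right half of \eqref{eq:sandwich} with $T_k\leq u$ gives $F_k(x,y)\leq U$. If $r>1$ then eventually $y'<y$, and the left half with $S_k\leq u$ gives $1-F_k(x,y)\leq U$. By \eqref{eq:poisson} and Lemma \ref{lem:betabound},
\[
\E\big|\log U+k\Psi(\lambda/k)\big|\leq Ck^{3/4}.
\]
Since $\Psi(\lambda/k)\to\Psi(r)>0$, we have $U\to0$ in probability.
\end{proof}

\section{Construction of the inverse and proof of the theorems}\label{sec:proofs}

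The first stage is a squeezing argument of the kind used in \cite{DOV22,Wu23}.

\begin{proof}[Proof of Proposition \ref{prop:sheet}]
We may assume $y<y'$. Take $a<x_-<x<x_+$. By Proposition \ref{prop:lln}, $S_k(x_-,\cdot)\to u(x_-,\cdot)$ and $T_k(x_+,\cdot)\to u(x_+,\cdot)$ pointwise in probability. So \eqref{eq:sandwich} places $\beta_k(y')/\beta_k(y)$ between two quantities which converge to $u(x_\pm,y')/u(x_\pm,y)$. Letting $x_\pm\to x$ proves the first assertion.

The process $y\mapsto\bar u_{r,s}(x,y)$ is stationary, with mean $1$ and finite variance. Moving $y$ by $h$ translates the $j$th space variable of each chaos kernel by $h(s_j-r)/(s-r)$. The inner product of an $L^2$ function with its translate tends to $0$ as the translation tends to infinity. By dominated convergence, the covariance of the process therefore tends to $0$ as $|h|\to\infty$. Its averages over $[y-N,y]$ converge to $1$ in $L^2$, which gives \eqref{eq:average}.
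\end{proof}

We turn to Theorem \ref{thm:inverse}. Fix $s$ and take $(a,b)=(-Ls,-L(t-s))$. The next lemma shows that the obstacle is felt only at times near $s$. We write $\Q_{x,y}[\,\cdot\,]$ for expectation under $\Q_{x,y}$.

\begin{lemma}\label{lem:local}
Let $0<\delta<\min(s,t-s)$. There are random functions $\Gamma_{k,L}:\R^2\to[0,1]$ such that for all $x,y\in\R$, in probability as $L\to\infty$,
\[
\sup_{k\geq0}\Big|F_k(x,y)-\Q_{x,y}\big[\Gamma_{k,L}(X_{s-\delta},X_{s+\delta})\big]\Big|\longrightarrow0.
\]
\end{lemma}

\begin{proof}
Put $s_\pm=s\pm\delta$. For $\varepsilon>0$ consider the affine functions
\[
\ell_-(r)=\varepsilon(r-s+\delta/2),\qquad\ell_+(r)=\varepsilon(s-r+\delta/2).
\]
They satisfy $\ell_\pm(s_\pm)=-\varepsilon\delta/2$, $\ell_-(0)<0$, $\ell_+(t)<0$ and
\[
\big(s+\ell_\pm(0)\big)\big(t-s+\ell_\pm(t)\big)=s(t-s)+t\varepsilon\delta/2+O(\varepsilon^2).
\]
Fix $\varepsilon$ so small that all the factors on the left are positive and both products exceed $s(t-s)$. Choose $\kappa$ with $\kappa t$ larger than $s(t-s)$ and smaller than both products, and let $K=\lfloor\kappa L^2\rfloor$. By Proposition \ref{prop:lln}, in probability,
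\begin{equation}\label{eq:K}
F_K(x,y)\to0,\qquad F_K\big(L\ell_\pm(0),L\ell_\pm(t)\big)\to1.
\end{equation}
As $F_k$ decreases in $k$, we can take $\Gamma_{k,L}=0$ for $k>K$. We also take $\Gamma_{0,L}=1$.

Let $1\leq k\leq K$. By \eqref{eq:flow} and Fubini's theorem,
\[
\nu(\mathrm{d}\z,\mathrm{d}\z')=\frac{M_k^{0,s_-}(a\one_k,\z)\,M_k^{s_-,s_+}(\z,\z')\,M_k^{s_+,t}(\z',b\one_k)}{M_k(a\one_k,b\one_k)}\,\Delta_k(\z)^2\Delta_k(\z')^2\rd\z\rd\z'
\]
is a probability measure on $\mathcal W_k\times\mathcal W_k$. It does not depend on $x$ or $y$. Write $\Pi^{r,r'}$ for the function of Lemma \ref{lem:mono} built from $u_{r,r'}$, and set
\begin{gather*}
\Pi_1=\Pi^{0,s_-}(a\one_k,x;\z,X_{s_-}),\qquad
\Pi_2=\Pi^{s_-,s_+}(\z,X_{s_-};\z',X_{s_+}),\\
\Pi_3=\Pi^{s_+,t}(\z',X_{s_+};b\one_k,y).
\end{gather*}
Apply \eqref{eq:flow} to $M_{k+1}((a\one_k,x),(b\one_k,y))$ at the times $s_-$ and $s_+$. A point of $\mathcal W_{k+1}$ is a pair $(\z,z)$ with $\z\in\mathcal W_k$ and $z>z_k$, and $\Delta_{k+1}(\z,z)^2=\Delta_k(\z)^2\prod_i(z-z_i)^2$. Substituting the definitions, we obtain
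\begin{equation}\label{eq:three}
F_k(x,y)=\int\Q_{x,y}[\Pi_1\Pi_2\Pi_3]\rd\nu.
\end{equation}
Define $\Gamma_{k,L}$ by $\Gamma_{k,L}(X_{s_-},X_{s_+})=\int\Pi_2\rd\nu$. Since
\[
0\leq\Pi_2-\Pi_1\Pi_2\Pi_3\leq(1-\Pi_1)+(1-\Pi_3),
\]
it remains to bound the means of $1-\Pi_1$ and $1-\Pi_3$ uniformly in $k\leq K$.

Let $P(x,z)=\int\Pi^{0,s_-}(a\one_k,x;\z,z)\rd\nu$. By Lemma \ref{lem:mono} this lies in $[0,1]$ and is non-decreasing in both arguments. Put $x^*=L\ell_-(0)$, $y^*=L\ell_-(t)$ and $w=-L\varepsilon\delta/4$. By \eqref{eq:three} at $(x^*,y^*)$,
\[
F_K(x^*,y^*)\leq F_k(x^*,y^*)\leq\Q_{x^*,y^*}[P(x^*,X_{s_-})]\leq P(x^*,w)+\Q_{x^*,y^*}(X_{s_-}>w).
\]
For large $L$ we have $x\geq x^*$, and therefore
\begin{align*}
\int\Q_{x,y}[1-\Pi_1]\rd\nu&\leq\Q_{x,y}(X_{s_-}<w)+1-P(x^*,w)\\
&\leq\Q_{x,y}(X_{s_-}<w)+\Q_{x^*,y^*}(X_{s_-}>w)+\big(1-F_K(x^*,y^*)\big).
\end{align*}
This bound does not involve $k$. Its first term tends to $0$ because $w\to-\infty$. By shear invariance its second term has the law of $\Q_{0,0}(X_{s_-}>L\varepsilon\delta/4)$, which tends to $0$. Its third term tends to $0$ by \eqref{eq:K}. The same argument, with $\ell_+$, the time $s_+$ and monotonicity in $y$, handles $1-\Pi_3$.
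\end{proof}

Write $A=u_{0,s}$ and $B=u_{s,t}$. For a measurable function $G:\R\to[0,1]$ let
\[
T^G(x,y)=\int A(x,z)G(z)B(z,y)\rd z,\qquad S^G=u-T^G=T^{1-G}.
\]
We shall deduce from Lemma \ref{lem:local} that every limit of the kernels $T_k$ has the form $T^G$. The following lemma shows that \eqref{eq:sandwich} then forces the obstacle to have a sharp edge.

\begin{lemma}\label{lem:edge}
Almost surely the following holds. Let $G:\R\to[0,1]$ be measurable, and neither a.e.\ $0$ nor a.e.\ $1$. Suppose that for some $y<y'$ and some number $\rho^*$,
\begin{equation}\label{eq:edge}
\frac{S^G(x',y')}{S^G(x',y)}\leq\rho^*\leq\frac{T^G(x,y')}{T^G(x,y)}\qquad\text{for all rational }x,x'.
\end{equation}
Then there is $\zeta\in\R$ with $G=1_{(\zeta,\infty)}$ a.e.\ and $\rho^*=B(\zeta,y')/B(\zeta,y)$.
\end{lemma}

\begin{proof}
For $c'<c$ the ratio $A(x,c)/A(x,c')$ increases in $x$. By shear invariance it equals $e^{x(c-c')/s}$ times a positive variable whose law does not depend on $x$. So almost surely, for all rational $c'<c$, it tends to $0$ as $x\to-\infty$ and to $\infty$ as $x\to\infty$. We work on this event.

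The function $\rho(z)=B(z,y')/B(z,y)$ is continuous and strictly increasing. The function $g_x(z)=A(x,z)/A(0,z)$ is decreasing if $x<0$ and increasing if $x>0$. We claim that
\begin{enumerate}
\item[(i)] if $G$ is not a.e.\ $0$ on $(-\infty,c)$, then $\rho^*\leq\rho(c)$;
\item[(ii)] if $G$ is not a.e.\ $1$ on $(c,\infty)$, then $\rho^*\geq\rho(c)$.
\end{enumerate}
By continuity of $\rho$ we may assume that $c$ is rational. For (i), choose a rational $c'<c$ such that $G$ is not a.e.\ $0$ on $(-\infty,c')$. For $x<0$, splitting the integral at $c$ gives
\[
T^G(x,y')\leq\rho(c)\,T^G(x,y)+g_x(c)\,u(0,y'),
\]
while
\[
T^G(x,y)\geq g_x(c')\int_{-\infty}^{c'}A(0,z)G(z)B(z,y)\rd z.
\]
The last integral is positive, and $g_x(c)/g_x(c')\to0$ as $x\to-\infty$. So the right half of \eqref{eq:edge} gives (i). For (ii), choose a rational $c'>c$ such that $G$ is not a.e.\ $1$ on $(c',\infty)$. For $x>0$ we have
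\[
S^G(x,y)\leq\rho(c)^{-1}S^G(x,y')+g_x(c)\,u(0,y),
\]
and $S^G(x,y')$ is at least a positive constant times $g_x(c')$. Letting $x\to\infty$, the left half of \eqref{eq:edge} gives $1/\rho^*\leq1/\rho(c)$.

The hypothesis of (i) holds for some $c$, and so does that of (ii). Hence $\rho^*=\rho(\zeta)$ for some $\zeta\in\R$. Now (i) shows that $G=0$ a.e.\ on $(-\infty,c)$ for every $c<\zeta$, and (ii) shows that $G=1$ a.e.\ on $(c,\infty)$ for every $c>\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
For fixed $L$, define $x_k$ by $(x_k-a)(-b)=kt/2$. For large $k$ we have $F_k(0,0)\leq F_k(x_k,0)$ by Lemma \ref{lem:mono}, and this tends to $0$ in probability by Proposition \ref{prop:lln}. Since $F_k(0,0)$ decreases in $k$, it follows that $k_L<\infty$ almost surely.

Let $\mathcal D$ be a countable set containing the rationals and the points named in the theorem. Every subsequence of the values of $L$ has a further subsequence along which the convergence in Lemma \ref{lem:local} is almost sure, for all $x,y\in\mathcal D$ and all rational $\delta$. It suffices to prove \eqref{eq:limT} and \eqref{eq:limbeta} almost surely along such a subsequence. Fix a realisation of the noise outside the exceptional null sets. As $0\leq F_k\leq1$, it is enough to identify the limits along any further subsequence on which $F_{k_L}$ and $F_{k_L+1}$ converge at all points of $\mathcal D^2$. Call these limits $F$ and $F'$.

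For $\delta\geq0$, the density of the law of $(X_{s-\delta},X_{s+\delta})$ under $\Q_{x,y}$ with respect to its law under $\Q_{0,0}$ is
\[
D^{x,y}_\delta=\frac{u(0,0)}{u(x,y)}\,\frac{u_{0,s-\delta}(x,X_{s-\delta})\,u_{s+\delta,t}(X_{s+\delta},y)}{u_{0,s-\delta}(0,X_{s-\delta})\,u_{s+\delta,t}(X_{s+\delta},0)}.
\]
By the continuity of the path and of the field, together with Scheff\'e's lemma, $D_\delta^{x,y}\to D_0^{x,y}$ in $L^1(\Q_{0,0})$ as $\delta\to0$. For small rational $\delta>0$, let $\Phi_\delta$ be a weak-$*$ limit point in $L^\infty(\Q_{0,0})$ of $\Gamma_{k_L,L}(X_{s-\delta},X_{s+\delta})$. Lemma \ref{lem:local} is uniform in $k$, so $F(x,y)=\Q_{0,0}[\Phi_\delta D_\delta^{x,y}]$ on $\mathcal D^2$. Let $\Phi$ be a weak-$*$ limit point of $\Phi_\delta$ as $\delta\to0$, and define $G$ by $G(X_s)=\Q_{0,0}[\Phi\mid X_s]$. Then $0\leq G\leq1$. Since $D_0^{x,y}$ is a function of $X_s$,
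\[
F(x,y)=\Q_{0,0}[\Phi D_0^{x,y}]=\Q_{x,y}[G(X_s)].
\]
In other words $T_{k_L}\to T^G$ on $\mathcal D^2$. The same argument for $F'$ gives $T_{k_L+1}\to T^{G'}$ for some $G'$.

Suppose that $G$ is neither a.e.\ $0$ nor a.e.\ $1$. Then $T^G$ and $S^G$ are positive, so eventually $k_L\geq1$ and we can pass to the limit in \eqref{eq:sandwich}. For any $y<y'$ in $\mathcal D$ this gives \eqref{eq:edge}, where $\rho^*$ is any limit point of $\beta_{k_L}(y')/\beta_{k_L}(y)$. By Lemma \ref{lem:edge}, $G=1_{(\zeta,\infty)}$ a.e.\ for some $\zeta\in\R$, and
\begin{equation}\label{eq:ratio}
\beta_{k_L}(y')/\beta_{k_L}(y)\to B(\zeta,y')/B(\zeta,y).
\end{equation}
The same reasoning applies to $G'$. So in all cases $G=1_{(\zeta,\infty)}$ and $G'=1_{(\zeta',\infty)}$ a.e., with $\zeta,\zeta'\in[-\infty,\infty]$.

The definition of $k_L$ gives $F(0,0)\geq v\geq F'(0,0)$, that is, $\zeta\leq\zeta_v\leq\zeta'$. By \eqref{eq:expansion} the kernel $T_{k_L}-T_{k_L+1}$ has rank one, so the $2\times2$ minors of its limit vanish. By the Cauchy--Binet formula this means that, for rational $x_1<x_2$ and $y_1<y_2$,
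\[
\int_{\zeta<z_1<z_2<\zeta'}\det[A(x_i,z_j)]\,\det[B(z_i,y_j)]\rd z_1\rd z_2=0.
\]
The integrand is strictly positive. Hence $\zeta=\zeta'=\zeta_v$, which proves \eqref{eq:limT}. As $\zeta_v$ is finite, \eqref{eq:ratio} applies and proves \eqref{eq:limbeta}.

Finally, we have the identity
\[
\frac y2+\frac{t-s}y\log\Lambda_v(y)=\zeta_v+\frac{t-s}y\log\frac{\bar u_{s,t}(\zeta_v,y)}{\bar u_{s,t}(\zeta_v,0)}.
\]
By shear invariance, for each $N$ the law of the finite variable $\sup_{|z|\leq N}|\log\bar u_{s,t}(z,y)|$ does not depend on $y$. So the logarithm on the right is tight as $y$ varies, and \eqref{eq:zeta} follows.
\end{proof}

\begin{proposition}\label{prop:quadrant}
The $\sigma$-field $\mathscr G=\sigma(u(x,y):x\leq0,\ y\leq0)$ equals $\F_t$.
\end{proposition}

\begin{proof}
Clearly $\mathscr G\subseteq\F_t$. If all coordinates of $\x$ and $\y$ are non-positive, then $M_n(\x,\y)$ is $\mathscr G$-measurable, by continuity. Fix $s\in(0,t)$. In Theorem \ref{thm:inverse} we have $a,b<0$, so $k_L$ and $\beta_k(y)$, $b<y\leq0$, are $\mathscr G$-measurable. By \eqref{eq:limbeta} and \eqref{eq:zeta}, so are $\Lambda_v(y)$, $y\leq0$, and $\zeta_v$.

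The quantiles $\zeta_v$ with $v$ rational are dense in $\R$. They determine the continuous density $A(0,z)B(z,0)/u(0,0)$ of $X_s$. For each $y\leq0$, the pairs $(\zeta_v,\Lambda_v(y))$ determine the continuous function $z\mapsto B(z,y)/B(z,0)$. By \eqref{eq:average}, $B(z,0)$ is $\mathscr G$-measurable for every $z$, and hence so is $A(0,z)$. Thus the continuous field $U(s,z)=u_{0,s}(0,z)$, $0<s<t$, is $\mathscr G$-measurable.

For $\chi\in C_c^\infty(\R)$ and $0<r<s<t$, the weak form of the SHE reads
\[
\int_r^s\!\!\int\chi U\rd W=\int\chi(z)\big(U(s,z)-U(r,z)\big)\rd z-\frac12\int_r^s\!\!\int\chi''(z)U(q,z)\rd z\rd q,
\]
so these stochastic integrals are $\mathscr G$-measurable. Take $\chi\geq0$ with $\sum_{j}\chi(\cdot-j)=1$, the sum being over the integers. For $\phi\in C_c((0,t)\times\R)$ define the predictable field
\[
\phi_n(s,z)=U(s,z)\sum_{i,j}\frac{\phi(i/n,j/n)}{U(i/n,j/n)}\,1_{(i/n,(i+1)/n]}(s)\,\chi(nz-j),
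\]
where the sum is over the grid points in the support of $\phi$. For large $n$ the integral $\int\phi_n\rd W$ is $\mathscr G$-measurable. Almost surely $\phi_n\to\phi$ uniformly, with supports in a fixed compact set. Hence $\int\phi_n\rd W\to\int\phi\rd W$ in probability. These limits generate $\F_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $a$ to be the starting point of the layers. By \eqref{eq:beta}, Proposition \ref{prop:sheet} and its reflection, the whole kernel $u$ is $\sigma(\Z_t)$-measurable. Proposition \ref{prop:quadrant} gives $\F_t\subseteq\sigma(\Z_t)$, and the reverse inclusion is clear from \eqref{eq:chaos}.

For the second assertion we use the following consequence of the Gibbs property \cite{CH16,Ni21}. Let $(c,d)$ be bounded, and let $\mathscr E$ be generated by the variables $h_n(y)$ with $(n,y)\notin\{m,m+1\}\times(c,d)$. Given $\mathscr E$, the law of $(h_m,h_{m+1})$ on $[c,d]$ is absolutely continuous with respect to that of two independent Brownian bridges.

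The variables that are retained are measurable with respect to $\mathscr E\vee\sigma(h_m+h_{m+1})$. The sum and the difference of two independent Brownian bridges are independent. So for $c<y<d$ the conditional law of $h_m(y)-h_{m+1}(y)$ given this $\sigma$-field has no atoms. This $\F_t$-measurable variable is therefore not determined by the retained ones.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sheet}]
If $I\times J$ lies in no quadrant of the two stated forms, then at least one of the following holds: both intervals are unbounded below; both are unbounded above; $J=\R$; $I=\R$. The first case follows from Proposition \ref{prop:quadrant} by shear invariance, and the second from the first by reflection. If $J=\R$ and $a\in I$, then by Theorem \ref{thm:M} the data determine every $Z_n(a,\cdot)$, and Theorem \ref{thm:main} applies. The case $I=\R$ follows by reversing time.

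Conversely, take $a=x_0$. By \eqref{eq:beta} and Proposition \ref{prop:sheet}, the values of $u$ on $[x_0,\infty)\times(-\infty,y_0]$ are measurable with respect to $\sigma(Z_n(x_0,y):n\geq1,\ y\leq y_0)$. This is strictly smaller than $\F_t$ by the second assertion of Theorem \ref{thm:main}. The other quadrant follows by reflection.
\end{proof}

\section{Appendix}\label{sec:appendix}

We prove Proposition \ref{prop:free}. By shear invariance we may take $x=y=0$. Since $\E\bar Z_n=1$, the upper bound is Jensen's inequality. The lower bound and the integrability follow from the two estimates
\begin{equation}\label{eq:two}
\E\log\bar Z_n\geq-\tfrac12\log\E\bar Z_n^2,\qquad
\log\E\bar Z_n^2\leq\pi\sqrt{2t}\,n^{3/2}+tn.
\end{equation}

For the first estimate we use a theorem of Chen \cite[Theorem 1]{Ch23}. If $g$ is a standard Gaussian vector and $f$ is convex, with $\E e^{\lambda f(g)}<\infty$ for all $\lambda>0$, then $\lambda\mapsto\lambda^{-1}\log\E e^{\lambda f(g)}$ is convex on $\R$, its value at $0$ being $\E f(g)$.

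Let $(e_j)$ be an orthonormal basis of $L^2((0,t)\times\R)$ consisting of bounded functions. Put $g_j=\int e_j\rd W$ and $\xi_j=\sum_i\int_0^te_j(s,X^i_s)\rd s$, where $X^1<\cdots<X^n$ are the non-intersecting bridges, with expectation $\E^X$. Let
\[
Z^{(m)}=\E^X\exp\sum_{j\leq m}\big(g_j\xi_j-\xi_j^2/2\big).
\]
For real $c_1,\ldots,c_m$, the inner product of $Z^{(m)}$ with $\exp\sum_{j\leq m}(c_jg_j-c_j^2/2)$ is $\E^X\exp\sum_{j\leq m}c_j\xi_j$. By \eqref{eq:chaos} the same is true of $\bar Z_n$. Hence $Z^{(m)}=\E[\bar Z_n\mid g_1,\ldots,g_m]$, which converges almost surely to $\bar Z_n$. Now $\log Z^{(m)}$ is a convex Lipschitz function of $(g_1,\ldots,g_m)$. Chen's theorem at $\lambda=0,1,2$ gives
\[
\E\log Z^{(m)}\geq-\tfrac12\log\E\big[(Z^{(m)})^2\big]\geq-\tfrac12\log\E\bar Z_n^2.
\]
Fatou's lemma, applied to $Z^{(m)}-\log Z^{(m)}\geq0$, yields the first estimate in \eqref{eq:two}.

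For the second estimate, change variables by
\[
\vartheta=\log\frac s{t-s},\qquad\sigma(\vartheta)^2=\frac{s(t-s)}t,\qquad Y^i_\vartheta=\frac{X^i_s}{\sigma(\vartheta)}.
\]
Then $\mathrm{d}s=\sigma^2\rd\vartheta$, so that $\int_\R\sigma\rd\vartheta=\pi\sqrt t$ and $\int_\R\sigma^2\rd\vartheta=t$. This change turns a Brownian bridge into a stationary Ornstein--Uhlenbeck process, and $Y$ is the stationary system of $n$ non-intersecting such processes. We describe it together with an independent copy $Y'$. On $\mathcal W_n\times\mathcal W_n$ consider the operator
\[
\mathcal H=-\tfrac12\nabla^2+\tfrac18\big(|\y|^2+|\y'|^2\big)-\tfrac12n^2
\]
with Dirichlet boundary conditions. It is non-negative, and its normalised ground state
\[
\psi\propto\Delta_n(\y)\Delta_n(\y')e^{-(|\y|^2+|\y'|^2)/4}
\]
has eigenvalue $0$. By the Karlin--McGregor formula, $(Y,Y')$ is the stationary Markov process with density $\psi^2$ and semigroup $\psi^{-1}e^{-\vartheta\mathcal H}\psi$.

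Let $\tilde R_k$ be the correlation functions of $Y$. By \eqref{eq:chaos},
\[
\E\bar Z_n^2=1+\sum_{k\geq1}\int_{\vartheta_1<\cdots<\vartheta_k}\|\tilde R_k(\boldsymbol\vartheta,\cdot)\|_{L^2(\R^k)}^2\prod_{j=1}^k\sigma(\vartheta_j)\rd\boldsymbol\vartheta.
\]
Put $V_\eta(\y,\y')=\sum_{i,j}p_{2\eta}(y_i-y'_j)$. Expanding the exponential shows that
\begin{equation}\label{eq:FK}
\E\exp\int_{-N}^N\sigma(\vartheta)V_\eta(Y_\vartheta,Y'_\vartheta)\rd\vartheta
\end{equation}
is the same series, with the times restricted to $[-N,N]$ and $\tilde R_k$ convolved with $p_\eta$ in each space variable. By monotone convergence it tends to $\E\bar Z_n^2$ as $\eta\downarrow0$ and $N\uparrow\infty$. It therefore suffices to bound \eqref{eq:FK}.

We claim that for real $f\in C_c^\infty(\mathcal W_n\times\mathcal W_n)$ with $\|f\|_2=1$,
\begin{equation}\label{eq:form}
\int V_\eta f^2\leq\sqrt{2n}\,\|\nabla f\|_2.
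\end{equation}
The left side is an average over $w$ of $\sum_{i,j}\int_{\{y_i=y_j'+w\}}f^2$, each integral being over the remaining $2n-1$ variables. Translating all of $\y'$ by $w$ reduces us to the case $w=0$. Put $y_0=y_0'=-\infty$, and split the hyperplane $\{y_i=y_j'\}$ according to whether $y'_{j-1}\leq y_{i-1}$ or not.

On the first part, $y'_j$ is the smallest coordinate of $\y'$ exceeding $y_{i-1}$. So for given $i$, the index $j$ is determined by the variables other than $y_i$. The first parts, summed over $j$, thus contribute at most
\[
\int\sup_{y_i}f^2\leq\int|f|\,|\partial_{y_i}f|\leq\|\partial_{y_i}f\|_2,
\]
where the first integral omits $y_i$. On the second part, $y_i$ is the smallest coordinate of $\y$ exceeding $y'_{j-1}$. In the same way the second parts, summed over $i$, contribute at most $\|\partial_{y'_j}f\|_2$. Adding these $2n$ bounds and applying the Cauchy--Schwarz inequality proves \eqref{eq:form}.

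Write $e=\langle f,\mathcal Hf\rangle\geq0$. Then $\|\nabla f\|_2^2\leq n^2+2e$, so for a constant $\sigma\geq0$,
\[
\langle f,(\sigma V_\eta-\mathcal H)f\rangle\leq\sqrt2\,\sigma n^{3/2}+2\sigma\sqrt{ne}-e\leq\mu(\sigma):=\sqrt2\,\sigma n^{3/2}+\sigma^2n.
\]
The smooth compactly supported functions are a form core for $\mathcal H$, and $V_\eta$ is bounded. Hence $e^{\vartheta(\sigma V_\eta-\mathcal H)}$ has norm at most $e^{\vartheta\mu(\sigma)}$ for $\vartheta\geq0$. If $\sigma(\cdot)$ is replaced by a step function, the Feynman--Kac formula expresses \eqref{eq:FK} as $\langle\psi,\mathcal P\psi\rangle$, where $\mathcal P$ is a product of such operators. Approximating $\sigma(\cdot)$ uniformly by step functions, we conclude that \eqref{eq:FK} is at most
\[
\exp\int_\R\mu(\sigma(\vartheta))\rd\vartheta=\exp\big(\pi\sqrt{2t}\,n^{3/2}+tn\big).
\]
This proves the second estimate in \eqref{eq:two}. \qed

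\end{document}
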